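\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\lge}{|\log\eps|}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ent}{Ent}

\title{Eliashberg Theory and the BCS Energy Gap\\ from the Electron--Phonon Hamiltonian}
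\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We derive the Migdal--Eliashberg theory of superconductivity from the three-dimensional Holstein Hamiltonian. After the thermodynamic limit, the normal and anomalous Green's functions of the many-body Gibbs state converge to those given by the Eliashberg equations as the phonon frequency $\eps$ tends to zero. This holds for every coupling below the instability of the static lattice and at every temperature of order $\eps$. It includes the superconducting phase, which is selected by a pair field equal to an arbitrarily small multiple of $\eps$. At weak coupling the many-body density of states converges to that of BCS theory, and the ratio of the energy gap at low temperature to the critical temperature tends to $\pi e^{-\gamma}$.
\end{abstract}

\section{Introduction and Main Results}

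The Holstein Hamiltonian \cite{Hol}
\begin{multline*}
H=\sum_{x,y,\sigma}\xi(x,y)c^*_{x\sigma}c_{y\sigma}+\frac12\sum_x\bigl(-\eps^2\partial_{q_x}^2+q_x^2\bigr)+g\sum_xq_x(n_x-\rho)\\
+\eps h\sum_x\bigl(c^*_{x\uparrow}c^*_{x\downarrow}+c_{x\downarrow}c_{x\uparrow}\bigr)
\end{multline*}
is the basic microscopic model of a conventional superconductor. It describes electrons on the torus $\Lambda=(\mathbb Z/L\mathbb Z)^3$ whose density $n_x$ is coupled to one oscillator of frequency $\eps$ per site. The operator $\xi$ is multiplication by $\xi(k)=2\sum_{j=1}^3(1-\cos k_j)-\mu$ in Fourier space. We assume $0<\mu<4$, so that the Fermi surface $S=\{\xi=0\}$ is convex with positive Gauss curvature \cite{ES}. We normalise $\ud k$ to total mass one and put $\rho=2\int1(\xi<0)\ud k$. Subtracting $\rho$ only shifts the $q_x$ and the chemical potential. The last term is Bogoliubov's symmetry breaking field. We study the Gibbs state $\langle\cdot\rangle$ at inverse temperature $\beta=1/(\eps T)$ as $\eps\to0$, the limit of heavy ions, with $g$, $T$ and $h$ fixed.

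Much is known about the BCS gap equation \cite{BCS}. In particular the ratio of the energy gap to the critical temperature tends to $\pi e^{-\gamma}$, with $\gamma$ Euler's constant, at weak coupling \cite{HS1} and at low density \cite{HS2,Lau}; see also \cite{HL}. These results start from the BCS functional. Its derivation from a many-body Hamiltonian is known for reduced Hamiltonians of mean-field type, see \cite{Haag,DP,HP} and the references there. For local interactions the Cooper instability has been studied by renormalisation group methods \cite{FT,FMRT}, but these works do not construct the paired state.

For electrons and phonons the accepted effective theory is that of Migdal \cite{Mig} and Eliashberg \cite{Eli}. It rests on ``Migdal's theorem'', a formal estimate of individual diagrams. Its range of validity is still discussed in the physics literature \cite{Est,YA2,PEAC}. The mathematical works on this theory \cite{KAY,Rens} take its equations as given. Here we derive them from $H$. To our knowledge this is the first derivation of a gap equation for a Fermi surface from a many-body Hamiltonian with local interactions in three dimensions.

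The theory presupposes that the lattice does not distort. This restricts the coupling as follows.

\begin{defn}
The Lindhard function and the Born--Oppenheimer energy of $V\colon\Lambda\to\mathbb R$ are
\begin{gather*}
\Pi(p)=\int\frac{\sgn\xi(k+p)-\sgn\xi(k)}{\xi(k+p)-\xi(k)}\ud k,\\
\mathcal E_g(V)=\sum_x\Bigl(\frac{V_x^2}{2g^2}+(1-\rho)V_x\Bigr)-\Tr|\xi+V|+\Tr|\xi|.
\end{gather*}
The critical coupling $g_c$ is the supremum of all $g>0$ for which $g^2\sup\Pi\le1$ and $L^{-3}\inf_V\mathcal E_g(V)\to0$ as $L\to\infty$.
\end{defn}

Up to a constant, $\mathcal E_g(gq)$ is the ground state energy of $H$ at $\eps=0$ and frozen $q$. The first condition is the infinitesimal form of the second. We show below that $\Pi$ extends continuously to $p=0$ and that $g_c>0$.

Let $\ud\nu=\delta(\xi(k))\ud k$, $N_0=\nu(S)$, $\lambda=g^2N_0$, and
\[
\omega_n=(2n+1)\pi T,\qquad\lambda_m(p)=\frac{g^2}{(2\pi mT)^2+1-g^2\Pi(p)}.
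\]
In the angular form of \cite{YA1}, the Eliashberg equations for $\theta_n(k)$, $n\in\mathbb Z$, $k\in S$, are
\begin{equation}\label{eq:E}
\theta_n(k)=\arg\Bigl(\omega_n+ih+\pi T\sum_m\int_S\lambda_{n-m}(k-k')\,e^{i\theta_m(k')}\ud\nu(k')\Bigr).
\end{equation}
We require $0\le\theta_n\le\pi/2$ and $\theta_{-n-1}=\pi-\theta_n$ for $n\ge0$. The gap function is $\Delta_n=\omega_n\tan\theta_n$. On the many-body side let $\Psi_x=(c_{x\uparrow},c^*_{x\downarrow})^{\mathsf T}$ and define the $2\times2$ Green's function
\[
\mathcal G_n(x)=\int_0^\beta e^{-i\eps\omega_nt}\bigl\langle e^{tH}\Psi_xe^{-tH}\Psi_0^*\bigr\rangle\ud t.
\]
We write $\sigma_j$ for the Pauli matrices and $\mathcal P(x)=\mathrm{p.v.}\int e^{ikx}\xi(k)^{-1}\ud k$.

\begin{thm}\label{thm:main}
Let $0<g<g_c$, $T>0$ and $h>0$. Then \eqref{eq:E} has a unique solution $\theta^h$, and for all $n\in\mathbb Z$, $x\in\mathbb Z^3$ and small $\eps$,
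\[
\limsup_{L\to\infty}\Bigl\|\mathcal G_n(x)-\mathcal P(x)\sigma_3-\pi\int_Se^{ikx}\bigl(\sigma_1\sin\theta^h_n(k)-i\cos\theta^h_n(k)\bigr)\ud\nu(k)\Bigr\|\le C\eps^{c}.
\]
Here $c>0$ depends only on $\mu$, and $C$ does not depend on $\eps$.
\end{thm}

As $h\downarrow0$, $\theta^h$ converges to a solution $\theta^0$ of \eqref{eq:E} with $h=0$. We call $T$ \emph{superconducting} if $\sin\theta^0\not\equiv0$, and let $T_c$ be the supremum of such $T$. Let $F_n=\frac12\Tr\sigma_1\mathcal G_n(0)$ be the local anomalous Green's function.

\begin{cor}\label{cor:pair}
Let $0<g<g_c$. All sufficiently small $T$ are superconducting, and $T_c\le\sqrt{\lambda/12}$. At every superconducting $T$ and for all $n$,
\[
\lim_{h\downarrow0}\lim_{\eps\to0}\liminf_{L\to\infty}F_n=\pi\int_S\sin\theta_n^0\ud\nu>0,
\qquad
\lim_{\eps\to0}\liminf_{L\to\infty}\frac{\partial F_n}{\partial h}\Big|_{h=0}=\infty.
\]
\end{cor}

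The second limit concerns the Gibbs state with no pair field. For free electrons it equals $\pi N_0/|\omega_n|$. In the first limit the order matters: we do not prove long-range order at fixed $\eps>0$.

At weak coupling we recover BCS theory. For $0<t<1$ let $\Xi(t)>0$ be the BCS gap at temperature $t$, both in units of the critical temperature. That is,
\[
\mathcal F\Bigl(\frac{\Xi(t)}t\Bigr)=\log\frac1t,\qquad
\mathcal F(x)=\sum_{n\in\mathbb Z}\Bigl(\frac1{|2n+1|}-\frac1{\sqrt{(2n+1)^2+x^2/\pi^2}}\Bigr).
\]

\begin{thm}\label{thm:weak}
Let $\bar\Pi=N_0^{-2}\iint\Pi(k-k')\ud\nu(k)\ud\nu(k')$. As $g\to0$,
\[
T_c=\Bigl(\frac{2e^\gamma}\pi+o(1)\Bigr)\exp\Bigl(-\frac1\lambda-\frac32+\frac{\bar\Pi}{N_0}\Bigr).
\]
Let $T=tT_c$ with $0<t<1$, and define the many-body density of states $\varrho$ by
$\langle\{e^{isH}c_{0\uparrow}e^{-isH},c^*_{0\uparrow}\}\rangle=\int e^{-isE}\ud\varrho(E)$. Then for every $u\in C_c(\mathbb R)$,
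\[
\Bigl|\frac1{\eps T_cN_0}\int u\Bigl(\frac E{\eps T_c}\Bigr)\ud\varrho(E)-\int_{|E|>\Xi(t)}\frac{u(E)\,|E|}{\sqrt{E^2-\Xi(t)^2}}\ud E\Bigr|\longrightarrow0
\]
on taking the upper limits $L\to\infty$, $\eps\to0$, $h\downarrow0$, $g\to0$ in this order.
\end{thm}

Since $\Xi(t)\to\pi e^{-\gamma}$ as $t\to0$, this is the universal ratio of \cite{HS1,Lau}, now for the spectral function of $H$. The weak coupling prefactor of Eliashberg theory is known in the physics literature, see \cite{Mar}.

Our estimates for Gaussian potentials adapt the method of Black, Drogin and Hern\'andez \cite{BDH} for the Anderson model. It combines the noncommutative Khintchine inequality, $\ell^q$ bounds on the resolvent and concentration. The proof that $g_c>0$ follows Frank, Lewin, Lieb and Seiringer \cite{FLLS} and Rumin \cite{Rum}. The main new difficulty is that the phonon field is not Gaussian. It is within $\eps$ of a Gaussian field, but $\eps$ is also the size of the gap.

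\section{Proof}

Integrating out the electrons writes $\mathcal G_n$ as an average of resolvents of a self-adjoint operator, with respect to a probability measure on phonon paths. We first show that this measure is close to a Gaussian one in relative entropy. Next we compute the resolvent for the Gaussian field plus a static, slowly varying potential. Finally we show that the remaining part of the true field does not contribute.

Throughout, $\eps$ is small and $L\ge L_0(\eps)$. Thus momentum sums may be replaced by integrals, and translation invariant kernels on $\Lambda$ are periodisations of exponentially decaying kernels on $\mathbb Z^3$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $\|X\|_{L^q}\le C_{q,\delta}\,\eps^{-\delta}Y$ for all $q<\infty$ and $\delta>0$. This is preserved under maxima over polynomially many variables. We call $X$ \emph{negligible} if $X\prec\eps^j$ for all $j$. With $\alpha$ from Proposition~\ref{p:fermi} we put
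\[
\Omega=\eps\lge^{10},\quad\vartheta=\lge^{-3},\quad R=\lceil\eps^{-1/4}\rceil,\quad K=\eps^{-\delta_0},\quad N=K^{1/2},\quad\kappa=\eps K^{12/\alpha}.
\]
We write $X\prec_KY$ if $X\prec K^CY$ with $C$ independent of $\delta_0$. The number $\delta_0>0$ is chosen so small that each of the finitely many bounds $\prec_K\eps^c$ below, where $c>0$ is independent of $\delta_0$, is still a positive power of $\eps$. Schatten norms are denoted by $\|\cdot\|_q$, the norm of $\ell^2(\Lambda)$ by $|\cdot|$, and $\langle r\rangle=1+|r|$.

Let $f(E)=\sqrt{E^2+\Omega^2}$ and $\bar y=f(y)$. Then
\begin{equation}\label{eq:f}
f'(E)=\frac1\pi\int_{\mathbb R}\re\frac1{E-i\bar y}\ud y,\qquad\frac1{f(E)}=\frac1\pi\int_{\mathbb R}\im\frac1{E-i\bar y}\,\frac{\ud y}{\bar y}.
\end{equation}
Define $\Pi_\Omega$ like $\Pi$, with $f'$ in place of $\sgn$. Its integrand lies between $0$ and $2/[f(\xi(k))+f(\xi(k+p))]$.

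\begin{prop}\label{p:fermi}
There is $0<\alpha\le1$ such that for $|p|\ge\eps$
\begin{equation}\label{eq:two}
\int\frac{\ud k}{f(\xi(k))f(\xi(k+p))}\prec\frac1\eps\Bigl(\frac\eps{|p|}\Bigr)^{\alpha/3}.
\end{equation}
The function $\Pi$ is H\"older continuous and $\|\Pi_\Omega-\Pi\|_\infty\le C\Omega^c$. Moreover $\|\Pi_\Omega\|_{H^{3/2+\delta}}\le C_\delta\eps^{-2\delta}$ for small $\delta>0$, and $\|f(\xi)^{-1/2}\|_{\ell^2\to\ell^6}\prec1$, also for vector-valued functions.
\end{prop}

\begin{proof}
The functions $(\xi(\cdot+p)-\xi)/|p|$ and their limits $e\cdot\nabla\xi$, $|e|=1$, form a compact family of trigonometric polynomials. None vanishes identically on a level surface $\{\xi=E\}$ with $|E|$ small, since such a closed convex surface is not invariant under a translation. By analyticity and compactness their order of vanishing on these surfaces is uniformly bounded. The van der Corput sublevel estimate and the coarea formula give, for some $\alpha$,
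\begin{equation}\label{eq:shell}
\bigl|\{k:|\xi(k)|\le s,\ |\xi(k+p)|\le s\}\bigr|\le Cs\,(s/|p|)^\alpha.
\end{equation}
So the integral in \eqref{eq:two} is at most $C\lge/s+C\Omega^{-2}s(s/|p|)^\alpha$. We choose $s=\eps(|p|/\eps)^{\alpha/3}$.

For $|p|\le p_0$ with $p_0$ small we use $\Pi_\Omega(p)=\int_0^1\!\int f''\bigl((1-u)\xi(k)+u\xi(k+p)\bigr)\ud k\ud u$. The argument of $f''$ has a uniformly smooth density of states near $0$, so $\Pi_\Omega$ converges at rate $\Omega$. For $|p|>p_0$ the integrands of $\Pi_\Omega$ and $\Pi$ are bounded in $L^{1+\alpha/2}(\ud k)$ by \eqref{eq:shell}. They differ by $O(\Omega^{1/2})$ outside a set of measure $O(\Omega^{1/2})$. This gives the rate $\Omega^c$. Since $|\nabla\Pi_\Omega|\le C\Omega^{-2}$ for all small $\Omega$, H\"older continuity follows.

Let $\sR_y=(\xi-i\bar y)^{-1}$. By stationary phase the measures on the level surfaces near $S$ have Fourier transforms $O(1/\langle r\rangle)$. For $\bar y\le1$ the coarea formula thus gives $|\sR_y(r)|\le C\lge/\langle r\rangle$, while analyticity gives $|\sR_y(r)|\le C\bar y^{-1}e^{-c\bar y|r|}$. A geometric mean with small weight on the second bound yields
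\[
|\sR_y(r)|\prec\langle r\rangle^{-1}(1+\bar y\langle r\rangle)^{-1}.
\]
This is also true for $\bar y\ge1$, and for $f(\xi)^{-1}$ with $\bar y=\Omega$. So the kernel of $f(\xi)^{-1}$ has $\ell^3$ norm $\prec1$, and Young's inequality bounds it from $\ell^{6/5}$ to $\ell^6$. This is the last claim. By \eqref{eq:f} the Fourier coefficients of $\Pi_\Omega$ are $-\pi^{-1}\int\re\sR_y(r)^2\ud y\prec\langle r\rangle^{-3}(1+\Omega\langle r\rangle)^{-1}$. This gives the Sobolev bound.
\end{proof}

For a self-adjoint $U$ on $\ell^2(\Lambda)$ and a potential $\eta$ let
\[
w(U)=\Tr f(\xi+U),\qquad\cB_U(\eta)=w(U+\eta)-w(U)-\Tr f'(\xi+U)\eta.
\]
On potentials, $w$ has gradient $1-\rho+O(\Omega)$ and Hessian $\Pi_\Omega$ at $0$. The next proposition says that the stability of the lattice survives a relatively small background $U$. There is no restriction on the size of $\eta$.

\begin{prop}\label{p:stab}
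We have $g_c>0$. If $g_1<g_c$ and $\pm U\le\vartheta f(\xi)$, then for all potentials $\eta$,
\[
\cB_U(\eta)\le\frac{|\eta|^2}{2g_1^2}+C\Omega^2\lge\,|\Lambda|.
\]
\end{prop}

\begin{proof}
For $0\le s\le1$ let $\sH=(\xi+sU)\sigma_3+\Omega\sigma_1$, $\hat\eta=\eta\sigma_3$ and $\hat U=U\sigma_3$. Let $P$ and $P+\Gamma$ be the negative spectral projections of $\sH$ and $\sH+\hat\eta$. The diagonal blocks of $\Gamma$ with respect to $1-P$ and $P$ satisfy $\Gamma^{++}\ge0\ge\Gamma^{--}$ and $\Gamma^{++}-\Gamma^{--}=\Gamma^2$. Hence
\begin{equation}\label{eq:B}
0\le\cB_{sU}(\eta)=-\cK-\Tr\hat\eta\Gamma,\qquad\cK=\Tr|\sH|\Gamma^2.
\end{equation}

First take $s=0$, and let $\rho_x$ be the trace of $\Gamma^2(x,x)$. Write $|\sH|=\int_0^\infty1(|\sH|>e)\ud e$ and use $1(|\sH|\le e)(x,x)\le Ce$. The triangle inequality gives
\[
\cK\ge\sum_x\int_0^\infty\bigl(\sqrt{\rho_x}-\sqrt{Ce}\bigr)_+^2\ud e=c\sum_x\rho_x^2.
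\]
So the diagonal blocks contribute at most $\sum|\eta_x|\rho_x\le C|\eta|\cK^{1/2}$ to $|\Tr\hat\eta\Gamma|$. By Cauchy--Schwarz in an eigenbasis of $\sH$, the off-diagonal blocks contribute at most $C\|\Pi_\Omega\|_\infty^{1/2}|\eta|\cK^{1/2}$. Thus $\cB_0(\eta)\le C|\eta|^2$ uniformly in $\Omega$. Letting $\Omega\to0$ after $L\to\infty$ shows that $g_c>0$.

Now let $g_1<g_2<g_c$. We have $w(\eta)=\frac12\int f''(u)\Tr|\xi+\eta+u|\ud u$, where $f''/2$ is an even probability density. We apply $\mathcal E_{g_2}\ge-o(|\Lambda|)$ to $\eta+u$ for $|u|\le1$. For $|u|>1$ we first remove $u$ at the cost $|u||\Lambda|$. This gives
\[
w(\eta)\le w(0)+(1-\rho)\sum_x\eta_x+\frac{|\eta|^2}{2g_2^2}+C\Omega^2\lge\,|\Lambda|.
\]
By Young's inequality the claim follows for $U=0$ and every $g_1<g_c$.

It remains to show that $|\partial_s\cB_{sU}(\eta)|\le o(1)|\eta|^2$. By the Neumann series, adding $sU$ to $\xi$ changes $\langle v,\sR_yv\rangle$ by at most $2\vartheta\langle v,f(\xi)(f(\xi)^2+y^2)^{-1}v\rangle$. Since $\vartheta\lge\to0$, the second formula in \eqref{eq:f} gives $\frac12f(\xi)\le|\sH|\le2f(\xi)$. So $\pm\hat U\le2\vartheta|\sH|$, and
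\[
\dot P=\frac1{2\pi}\int(\sH-iy)^{-1}\hat U(\sH-iy)^{-1}\ud y
\]
has norm at most $\vartheta$. Let $\Theta=[\dot P,P]$. Then $\dot P=[\Theta,P]$, and the off-diagonal part of $\hat U$ is $[\Theta,\sH]$. Since $[\sH,\Gamma]=-[\hat\eta,P+\Gamma]$,
\[
\partial_s\cB_{sU}(\eta)=-\Tr\hat U\Gamma+\Tr\hat\eta\dot P=-\Tr\hat U(\Gamma^{++}+\Gamma^{--})+\Tr\Theta[\hat\eta,\Gamma].
\]
By \eqref{eq:B} and Cauchy--Schwarz, $\cK\le\||\sH|^{-1/2}\hat\eta\|_2^2\le C\lge|\eta|^2$. The same bound follows for $\|\hat\eta\Gamma\|_1$. So the derivative is at most $C\vartheta\lge|\eta|^2$ in absolute value.
\end{proof}

We now integrate out the electrons. Let $\mathfrak h=L^2([0,\beta];\mathbb C^2)$ and let $\hat\omega=-i\partial_t$ with antiperiodic boundary conditions. Its eigenvalues are $\eps\omega_n$, with eigenprojections $1_n$, and $1_{\le N}=\sum_{|n|\le N}1_n=1-1_{>N}$. Let $\iota_x\colon\mathfrak h\to\ell^2(\Lambda;\mathfrak h)$ be the inclusion at $x$. We write $X(x,y)=\iota_x^*X\iota_y$ and $X_n=1_nX1_n$. For a continuous real path $\phi=gq$ put
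\[
\cD_\phi=(\xi+\phi)\tau_1+\hat\omega\tau_2,\qquad G[\phi]=(\cD_\phi-i\eps h)^{-1},\qquad\tau_1=-\sigma_2,\quad\tau_2=\sigma_1.
\]
The operator $\cD_\phi$ is self-adjoint. With $\sH(t)=(\xi+\phi(t))\sigma_3+\eps h\sigma_1$ we have $(\partial_t+\sH)^{-1}=-iG[\phi]\sigma_1$. Let $\mathcal U_\phi$ be the time-ordered exponential of $-\int_0^\beta\sH(t)\ud t$. For $h>0$ the real number $e^{W_h(\phi)}=\det(1+\mathcal U_\phi)$ never vanishes, because $\partial_t+\sH$ is invertible. So it is positive, and it is nonnegative at $h=0$. The Feynman--Kac formula for the oscillators gives the standard representation \cite{BSS}
\begin{equation}\label{eq:FK}
\mathcal G_n(x)=-i\,\E_h\,G[\phi]_n(x,0)\,\sigma_1.
\end{equation}
Here $\E_h$ is the expectation for a probability measure $\PP_h$. It has density proportional to $\exp(W_h-(1-\rho)\sum_x\int\phi_x\ud t)$ with respect to the periodic Gaussian measure with action $\frac1{2g^2}\int(\eps^{-2}|\dot\phi|^2+|\phi|^2)\ud t$.

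We compare $\PP_h$ with the centred Gaussian measure $\Q$ with Cameron--Martin norm
\[
\|\eta\|_\Q^2=\int_0^\beta\bigl[g^{-2}(\eps^{-2}|\dot\eta|^2+|\eta|^2)-\langle\eta,\Pi_\Omega\eta\rangle\bigr]\ud t.
\]
Note that $g^2\Pi_\Omega\le1-c$ by Proposition~\ref{p:fermi}. The covariance of $\Q$ is $\sum_mD_m(x-y)e^{2\pi im(t-t')/\beta}$, where $\hat D_m$ equals $\eps T\lambda_m$ with $\Pi$ replaced by $\Pi_\Omega$. For smooth $F$ and bounded $u$ one has Moser's inequality $\|F(u)\|_{H^s}\le C(1+\|u\|_{H^s})$. Together with Proposition~\ref{p:fermi} it gives
\begin{equation}\label{eq:D}
0\le\hat D_m\le\frac{C\eps}{1+m^2},\qquad\|D_m\|_{\ell^1}+\|\langle r\rangle^{3/2}D_m\|_{\ell^2}\prec\frac\eps{1+m^2}.
\end{equation}
The map $\cS[X]=\E_\Q[\phi\tau_1X\tau_1\phi]$ is completely positive. With the unitaries $U_m=e^{2\pi imt/\beta}\tau_1$ it is given by $\cS[X](x,y)=\sum_mD_m(x-y)U_mX(x,y)U_m^*$. By the Schur product theorem,
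\begin{equation}\label{eq:S}
0\le\cS[X]\le\sum_m\frac{C\eps}{1+m^2}\bigoplus_xU_mX(x,x)U_m^*\qquad\text{for }X\ge0.
\end{equation}

We use three Gaussian inequalities. The first is the noncommutative Khintchine inequality, see \cite{vH}. For a centred Gaussian operator $X$ and $j\in\mathbb N$,
\begin{equation}\label{eq:NCK}
\E\Tr|X|^{2j}\le(2j)^j\bigl[\Tr(\E XX^*)^j+\Tr(\E X^*X)^j\bigr].
\end{equation}
Suppose that both variances have norm at most $v^2$ and Hilbert--Schmidt norm at most $\eps^{-C}v^2$. Then $\|X\|\prec v$. Taking $j\approx\lge^2$ also gives $\|X\|\le Cv\lge$ outside an event of negligible probability. The second is Pisier's inequality \cite{Pis}: for a smooth Banach space valued $F$ and an independent copy $\phi'$ of $\phi$,
\begin{equation}\label{eq:Pis}
\E\|F(\phi)-\E F\|^q\le(\pi/2)^q\,\E\|F'(\phi)\phi'\|^q,\qquad q\ge1.
\end{equation}
The third is Talagrand's inequality \cite{Tal,FU}: any probability measure $\PP$ admits a coupling $\phi\sim\PP$, $\phi_0\sim\Q$ with $\E\|\phi-\phi_0\|_\Q^2\le2\Ent(\PP|\Q)$, where $\Ent$ is the relative entropy.

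We call a static potential $V$ \emph{slow} if it extends to a smooth periodic function on $\mathbb R^3$ with $|\partial^jV|\le C_j\eps K\kappa^{|j|}$ for all $j$. We call an operator $\Sigma$ \emph{admissible} if it commutes with $\hat\omega$ and with translations, and
\[
\im\Sigma\ge0,\qquad\Sigma(r,0)=0\ \text{ for }|r|>2R,\qquad\sum_r\|\Sigma(r,0)\|\prec\eps.
\]
Let $G=G[\phi,\Sigma]=(\cD_\phi-i\eps h-\Sigma)^{-1}$. For every $\phi$, the Combes--Thomas argument gives
\begin{equation}\label{eq:CT}
\|G\|\le(\eps h)^{-1},\qquad\|G(x,y)\|\le C\eps^{-1}e^{-c\eps|x-y|}.
\end{equation}
So $G\iota_x$ and $\iota_x^*G$ change negligibly if a field with polynomially bounded moments is removed at distance more than $\eps^{-2}$ from $x$. By the resolvent identity this is also true in Hilbert--Schmidt norm, since $G[0](x,y)$ obeys \eqref{eq:CT} in that norm. We refer to this as \emph{locality}.

A slow potential may be much larger than the gap. Nevertheless it does not affect local quantities. This is in the spirit of Anderson's theorem \cite{And}.

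\begin{prop}\label{p:gauge}
Let $V$ be slow and $\Sigma$ admissible. For $|x-y|\le2R$,
\[
\|G[V,\Sigma](x,y)-G[0,\Sigma](x,y)\|\prec_K\eps^{1/4}.
\]
\end{prop}

\begin{proof}
We may take $y=0$. Let $M=G[sV,\Sigma]$ with $0\le s\le1$, so that $\partial_sM=-MV\tau_1M$. Since $\|G[0]\iota_z\|\le C\eps^{-1/2}$, the resolvent identity gives $\|M\iota_z\|+\|\iota_z^*M\|\prec_K\eps^{-1/2}$.

We write $V\tau_1$ as an approximate commutator. Let $v=\nabla\xi(k)$. Let $\chi(k)$ be a fixed smooth cutoff, equal to $1$ near $S$ and supported where $v\ne0$. Let $\psi\in C_c^\infty(\mathbb R^3)$ equal $1$ on the unit ball. Put
\[
\Phi(z,k)=\chi(k)\,\psi(\eps z/K)\int_0^{z\cdot v/|v|^2}V(z-uv)\ud u=\sum_{r\in\mathbb Z^3}\Phi_r(z)e^{ikr}.
\]
Then $\Phi_r(0)=0$, and $v\cdot\nabla_z\Phi=V(z)\chi(k)$ for $|z|<K/\eps$. Each derivative in $k$ costs a power of $K$. Hence $\sum_r\langle r\rangle\|\partial^j\Phi_r\|_\infty\prec_K\eps^{|j|}$ for $|j|\le2$. We regard the series as an operator $\Phi$, with $e^{ikr}$ the lattice shift. Taylor expansion gives
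\[
\|[V,\Phi]\|+\|[\Sigma,\Phi]\|\prec_KR\eps^2,\qquad\|\Phi\iota_0\|+\|\iota_x^*\Phi\|\prec_KR\eps.
\]
It also shows that $i[\xi,\Phi]$ has symbol $v\cdot\nabla_z\Phi$, up to an operator of norm $\prec_K\eps^2$. Therefore
\[
V\tau_1=i[M^{-1},\Phi]+V(1-\chi)\tau_1+Z_1+1(|z|\ge K/\eps)Z_2,
\]
with $\|Z_1\|\prec_KR\eps^2$ and $\|Z_2\|\le1$. Insert this in $\iota_x^*MV\tau_1M\iota_0$. The first term gives $i\iota_x^*[\Phi,M]\iota_0\prec_KR\eps^{1/2}$. The second is $\prec_K\eps^{1/2}$, because $(1-\chi)G[0]$ is bounded and so $\|(1-\chi)M\iota_0\|\le C$. The third is $\prec_KR\eps$. The last is negligible by \eqref{eq:CT}. Now integrate over $s$.
\end{proof}

For slow $V$ define $A=|\cD_V-i\Omega|=((\xi+V)^2+\hat\omega^2+\Omega^2)^{1/2}$. Take $\Sigma=0$ and $x=y$ in Proposition~\ref{p:gauge}, and consider the $\tau_2$ component at each frequency. This shows that $1(|\xi+V|\le e)(x,x)\le Ce$ for all $e\ge\eps$. Consequently
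\begin{equation}\label{eq:A}
\|A^{-1}(x,x)\|\le C\lge,\qquad\Tr A^{-2}(x,x)\prec\eps^{-1},\qquad A^{-1}\le CKf(\xi)^{-1}.
\end{equation}
The last bound follows from $f(\xi)^2\le CK^2A^2$. It will be important that the first two contain no power of $K$. From now on $B$ denotes a cube of side $\lceil\eps^{-6}\rceil$.

\begin{prop}\label{p:apriori}
Let $V$ be slow, $\Sigma$ admissible, $0\le s\le1$, $\phi\sim\Q$ and $G=G[V+s1_B\phi,\Sigma]$. Uniformly in $V,s,x$, both $G$ and $G^*$ satisfy
\begin{gather}
\|A^{1/2}GA^{1/2}\|\prec1,\label{eq:a1}\\
\|\iota_x^*G\|_2\prec\eps^{-1/2},\qquad\|G\iota_x\|_{\mathfrak h\to\ell^6(\Lambda;\mathfrak h)}\prec_K1.\label{eq:a2}
\end{gather}
The bounds \eqref{eq:a2} also hold without the cutoff $1_B$. If $\Sigma=0$ and $n$ is fixed, then
\begin{equation}\label{eq:a3}
\|\iota_x^*GA^{1/2}1_{\le2N}\|_2\prec N^{1/2},\qquad\|\iota_x^*1_{>N}G1_n\|_2\prec(\eps N)^{-1/2}.
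\end{equation}
\end{prop}

\begin{proof}
Let $\varphi=s1_B\phi\tau_1$ and $X=A^{-1/2}\varphi A^{-1/2}$. By \eqref{eq:S} and \eqref{eq:A},
\begin{equation}\label{eq:X}
\E X^2\le C\eps\lge\,A^{-1/2}1_BA^{-1/2}\le C\lge^{-9}.
\end{equation}
By \eqref{eq:NCK}, $\|X\|\le\vartheta$ outside an event of negligible probability. Since $A^{-1}(\cD_V-i\Omega)$ is unitary, $G^\Omega=(\cD_V+\varphi-i\Omega)^{-1}$ then satisfies $\|A^{1/2}G^\Omega A^{1/2}\|\le2$. Moreover $G=G^\Omega+G^\Omega ZG^\Omega+G^\Omega ZGZG^\Omega$ with $Z=\Sigma+i(\eps h-\Omega)$ and $\|Z\|\prec\eps$. On the exceptional event the same expansion around $G[V]$ gives a bound polynomial in $\eps^{-1}$ and $\|\varphi\|$. This proves \eqref{eq:a1}. The $\ell^6$ bound follows from \eqref{eq:a1}, \eqref{eq:A} and Proposition~\ref{p:fermi}.

Next write $G=G[V]-G[V](\varphi-\Sigma)G$. By \eqref{eq:A} and \eqref{eq:S},
\[
\|\iota_x^*G[V]\|_2^2\prec\eps^{-1},\qquad\E\|\iota_x^*G[V]\varphi A^{-1/2}\|_2^2\prec\eps\|\iota_x^*G[V]\|_2^2\prec1.
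\]
All moments of the norm of a Gaussian vector are comparable. With \eqref{eq:a1} and $\|\iota_x^*A^{-1/2}1_{\le2N}\|_2^2\prec N$, this gives the first bounds in \eqref{eq:a2} and \eqref{eq:a3}. Locality removes the cutoff in \eqref{eq:a2}.

Finally,
\[
\iota_x^*1_{>N}G1_n=-\iota_x^*1_{>N}G[V]\varphi A^{-1/2}(1_{\le N/2}+1_{>N/2})A^{1/2}G1_n.
\]
In the first part only the modes $|m|\ge N/2$ of $\phi$ contribute. This gains a factor $N^{-1/2}$ in the Hilbert--Schmidt estimate above, while $\|A^{1/2}G\|\prec\eps^{-1/2}$. In the second part we use $1_{>N/2}A^{1/2}G1_n=-AG[V]1_{>N/2}XA^{1/2}G1_n$. By \eqref{eq:S}, both variances of $1_{>N/2}X$ are at most $C\eps\lge(N^{-1}+1_{>N/4})A^{-1}$. So $\|1_{>N/2}X\|\prec N^{-1/2}$ by \eqref{eq:NCK}.
\end{proof}

\begin{prop}\label{p:ent}
For every fixed $h\ge0$ we have $\Ent(\PP_h|\Q)\prec\eps|\Lambda|$.
\end{prop}

\begin{proof}
Let $w_2(V)=w(0)+(1-\rho)\sum V_x+\frac12\langle V,\Pi_\Omega V\rangle$ and $w_3=w-w_2$. Then $\ud\PP_h=\mathcal Z_h^{-1}e^{\widetilde W_h}\ud\Q$, where $\widetilde W_h=W_h-\int w_2(\phi(t))\ud t$. By H\"older's inequality for Schatten norms on Fock space, $W_h(\phi)$ is at most the time average of its values at the static fields $\phi(t)$. Also $2\log(2\cosh(\beta E/2))\le\beta\sqrt{E^2+4/\beta^2}$. Therefore
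\begin{equation}\label{eq:up}
\widetilde W_h(\phi)\le\int_0^\beta w_3(\phi(t))\ud t.
\end{equation}

\emph{Step 1.} We show that $\E_\Q\widetilde W_h\ge-O_\prec(\eps|\Lambda|)$ for $h>0$. Let $W^\Omega$ be $W_h$ with $\eps h$ replaced by $\Omega$. The derivative of $W_h$ with respect to $\eps h$ is $\eps h\|G[\phi]\|_2^2$. So $W^\Omega-W_h\le\Omega^2\|G[\phi]\|_2^2\prec\eps|\Lambda|$ by \eqref{eq:a2}. We expand $W^\Omega(s\phi)$ to fourth order in $s$. We have $W^\Omega(0)\ge\beta w(0)$, and the odd terms have mean zero.

The Hessian is the density response of the quadratic Hamiltonian with gap $\Omega$. Up to negligible thermal corrections $O(\beta e^{-\beta\Omega})$, its symbol at frequency $m$ is obtained by multiplying the integrand of $\Pi_\Omega$ by
\[
\frac{e^2}{e^2+(2\pi m/\beta)^2},\qquad e=f(\xi(k))+f(\xi(k+p)).
\]
The set of $(k,p)$ with $e\le u$ has measure $O(u^2)$. So the symbol differs from $\Pi_\Omega$ by at most $C\min(\eps|m|,1)$ in $L^1(\ud p)$. By \eqref{eq:D}, the mean of the quadratic term is $\frac12\E_\Q\int\langle\phi,\Pi_\Omega\phi\rangle\ud t+O_\prec(\eps|\Lambda|)$.

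The fourth derivative is $-6\Tr\bigl((\cD_{s\phi}-i\Omega)^{-1}\phi\tau_1\bigr)^4$. For the field $1_B\phi$, the bounds \eqref{eq:a1}, \eqref{eq:X} and \eqref{eq:NCK} with $V=0$ show that it is $\prec\eps^2\Tr1_BA^{-2}\prec\eps|B|$. Each site contributes $\prec\eps^{-1}$ to the trace, by \eqref{eq:a2} and $\|1_B\phi\|\prec\eps^{1/2}$. By locality the cutoff matters only for a fraction $O(\eps^4)$ of the sites of $B$. By translation invariance, the mean of the fourth derivative without cutoff is thus $O_\prec(\eps|\Lambda|)$.

\emph{Step 2.} We show that for $\phi\sim\Q$ and fixed $t$,
\begin{equation}\label{eq:static}
\E\,w_3(\phi(t))=O_\prec(\eps^2|\Lambda|),\qquad\E|\nabla w_3(\phi(t))|^2\prec\eps^2|\Lambda|.
\end{equation}
We localise to $B$ as in Step 1 and use \eqref{eq:f}. Let $A_y=|\xi-i\bar y|$ and $X_y=A_y^{-1/2}1_B\phi(t)A_y^{-1/2}$. Then \eqref{eq:X} holds for $X_y$ and $A_y$. As before we get $\|X_y\|^2\prec\eps/\bar y$ and $\Tr X_y^4\prec\eps^2\Tr1_BA_y^{-2}$, and the perturbed resolvent $\sR_y'$ satisfies $\|A_y^{1/2}\sR'_yA_y^{1/2}\|\prec1$. So the fourth derivative of $w(s1_B\phi(t))$ is $\prec\eps^2\int\Tr1_BA_y^{-2}\ud y\prec\eps^2|B|$. This gives the first claim. The part of $\nabla w$ beyond linear order is
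\[
\frac1\pi\int\re(\sR_y\phi\sR'_y\phi\sR_y)(x,x)\ud y\prec\int\frac\eps{\bar y}\,A_y^{-1}(x,x)\ud y\prec\eps.
\]
This gives the second.

\emph{Step 3.} The entropy $\mathcal H=\Ent(\PP_h|\Q)$ is finite, since by \eqref{eq:up} $\widetilde W_h$ grows at most linearly. Take Talagrand's coupling $\phi=\phi_0+\eta$. At each time,
\[
w_3(\phi)=w_3(\phi_0)+\langle\nabla w_3(\phi_0),\eta\rangle+\cB_{\phi_0}(\eta)-\tfrac12\langle\eta,\Pi_\Omega\eta\rangle.
\]
Let $X=f(\xi)^{-1/2}\phi_0(t)f(\xi)^{-1/2}$ and $U=f(\xi)^{1/2}X1(|X|\le\vartheta)f(\xi)^{1/2}$. We have $\E X^2\le C\lge^{-9}$. By \eqref{eq:NCK} with $j\approx\lge^2$, the quantity $|\Lambda|^{-1}\E\|\phi_0-U\|_q^q$ is negligible for $q=1,2$. Since $|f'|\le1$ and $|f''|\le1/\Omega$,
\[
|\cB_{\phi_0}(\eta)-\cB_U(\eta)|\le2\|\phi_0-U\|_1+\Omega^{-1}\|\phi_0-U\|_2\,|\eta|.
\]
Fix $g<g_1<g_c$. We apply Proposition~\ref{p:stab} with a slightly larger coupling, and absorb the terms linear in $\eta$ by Young's inequality and \eqref{eq:static}. With \eqref{eq:up} and $\Pi_\Omega\ge0$ we obtain
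\begin{align*}
\log\mathcal Z_h+\mathcal H=\E_h\widetilde W_h
&\le\frac12\E\int\bigl(g_1^{-2}|\eta|^2-\langle\eta,\Pi_\Omega\eta\rangle\bigr)\ud t+O_\prec(\eps|\Lambda|)\\
&\le(g/g_1)^2\,\mathcal H+O_\prec(\eps|\Lambda|).
\end{align*}
For $h>0$, Step 1 and Jensen's inequality give $\log\mathcal Z_h\ge-O_\prec(\eps|\Lambda|)$. So both $\mathcal H$ and $\log\mathcal Z_h$ are $O_\prec(\eps|\Lambda|)$. Up to a factor independent of $h$, $\mathcal Z_h$ equals $\Tr e^{-\beta H}$, so it is log-convex in $h$. Hence $\log\mathcal Z_0\ge2\log\mathcal Z_1-\log\mathcal Z_2$, which settles the case $h=0$.
\end{proof}

We turn to the Eliashberg equations. Denote the expression inside $\arg$ in \eqref{eq:E} by $a_n+ib_n$.

\begin{prop}\label{p:eli}
For $h\ge0$, equation \eqref{eq:E} has a solution $\theta^h$ which is maximal for $n\ge0$, and $\theta^h\to\theta^0$ as $h\downarrow0$. Either $\sin\theta^0\equiv0$ or $\sin\theta^0>0$ everywhere. The first case holds for $T^2>\lambda/12$ and the second for small $T$.
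\end{prop}

\begin{proof}
For $n,m\ge0$ the kernels $\lambda^\pm_{nm}=\lambda_{n-m}\pm\lambda_{n+m+1}$ are positive, and
\begin{equation}\label{eq:ab}
a_n=\omega_n+\pi T\sum_{m\ge0}\int\lambda^-_{nm}\cos\theta_m\ud\nu,\qquad b_n=h+\pi T\sum_{m\ge0}\int\lambda^+_{nm}\sin\theta_m\ud\nu.
\end{equation}
Since $\sum_{m\ge0}\lambda^-_{nm}=\sum_{|j|\le n}\lambda_j$, we have $\omega_n\le a_n\le(1+C\lambda)\omega_n$. The map $\theta\mapsto\arctan(b/a)$ is increasing in $\theta$ and in $h$. Its iterates starting from $\pi/2$ decrease to the maximal solution. As $h\downarrow0$ these solutions decrease to a solution which dominates $\theta^0$ and hence equals it. The dichotomy follows from $\lambda^+>0$.

For small $T$ take $\tan\theta_n=\omega_0/\omega_n$ if $\omega_n\le1$, and $\theta_n=0$ otherwise. Then $b_n\ge c\lambda\omega_0\log(1/T)$ for $\omega_n\le1$, so this is a nonzero subsolution. Conversely, at $h=0$ the equation reads
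\[
\omega_n\sin\theta_n=\pi T\sum_{m\ge0}\int\bigl[\lambda_{n-m}\sin(\theta_m-\theta_n)+\lambda_{n+m+1}\sin(\theta_m+\theta_n)\bigr]\ud\nu.
\]
A nonzero solution attains its maximum over $n\ge0$ and $k\in S$, and there the first term is nonpositive. Thus $1\le2\lambda\sum_{j\ge1}(2\pi jT)^{-2}=\lambda/(12T^2)$.
\end{proof}

Fix $h>0$ and any solution $\theta$. Define a kernel $\cM$, diagonal in frequency, by
\[
\cM_n(r)=\mathcal P(r)\tau_1+\pi\int_Se^{ikr}(\tau_2\cos\theta_n+i\sin\theta_n)\ud\nu\qquad\text{for }|n|\le R,
\]
and $\cM_n(r)=G[0]_n(r,0)$ for $|n|>R$. For $|n|\le R$ the matrix $-i\cM_n(x)\sigma_1$ is the limit claimed in Theorem~\ref{thm:main}.

\begin{prop}\label{p:law}
Let $V$ be slow and $\phi\sim\Q$. Uniformly in $V$ and $|x-y|\le2R$,
\[
\|\E\,G[V+\phi](x,y)-\cM(x-y)\|\prec_K\eps^c.
\]
\end{prop}

\begin{proof}
Let $J(r)=\prod_j(1-|r_j|/R)_+$, whose Fourier transform is the Fej\'er kernel. Put $\Sigma=\cS[J\cM]$, where $J$ multiplies the kernel. We have $\|\cM(r)\|\prec1$ for $|r|\le2R$, and each $\im\cM_n$ is the Fourier transform of a positive measure of bounded mass. By \eqref{eq:D}, $\Sigma$ is admissible and $0\le\im\Sigma\le C\eps$.

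\emph{Step 1.} We show that $M=G[V,\Sigma]$ satisfies
\begin{equation}\label{eq:init}
\|M(x,y)-\cM(x-y)\|\prec_K\eps^c\quad(|x-y|\le2R),\qquad\|\cS[M]-\Sigma\|\prec_K\eps^{1+c}.
\end{equation}
For the first bound we may take $V=0$, by Proposition~\ref{p:gauge}. If $|n|>R$, the resolvent identity gives an error $\prec\|\Sigma\|/(\eps|n|)\prec1/R$. If $|n|\le R$, the symbol of $M_n$ is
\[
\frac{(\xi+u)\tau_1+\tilde a\tau_2+i\tilde b}{(\xi+u)^2+\tilde a^2+\tilde b^2}.
\]
Here $u,\tilde a,\tilde b$ are real, they and their gradients are $\prec R\eps$, and $\tilde b\ge\eps h$. The symbol is $\prec(|\xi|+\eps)^{-1}$. Near $S$ we use coordinates $(E,k')$ with $E=\xi(k)$ and $k'\in S$. Freezing $u,\tilde a,\tilde b$ at $k'$ costs $O_\prec(R\eps)$ in $L^1(\ud k)$. Integrating in $E$ then gives, with error $O_\prec(R^2\eps)$, the formula for $\cM_n(r)$ with $\arg(\tilde a+i\tilde b)$ in place of $\theta_n$. By Proposition~\ref{p:fermi}, $|\widehat{JD_m}-\eps T\lambda_m|\le C\eps^{1+c}/(1+m^2)$. So on $S$,
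\[
|\eps^{-1}(\tilde a+i\tilde b)-(a_n+ib_n)|\le C\eps^c+C(1+R-|n|)^{-1}.
\]
Since $|a_n|\ge|\omega_n|$, the two angles differ by $O(\eps^c+1/R)$. This proves the first bound.

For the second, write $\cS[M]-\Sigma=\cS[J(M-\cM)]+\cS[(1-J)M]$ and apply the Schur test at each frequency. The first term is handled by \eqref{eq:D} and the bound just proved. For the other we use the $\ell^6$ bound in \eqref{eq:a2} with $s=0$, together with
\[
\|(1-J)D_m\|_{\ell^{6/5}}\le\|\langle r\rangle^{3/2}D_m\|_{\ell^2}\|\langle r\rangle^{-3/2}(1-J)\|_{\ell^3}\prec\frac{\eps R^{-1/2}}{1+m^2}.
\]

\emph{Step 2.} Let $G=G_s=G[V+\sqrt s\,\phi,(1-s)\Sigma]$. We show that for all $x,y$,
\begin{equation}\label{eq:conc}
\|G(x,y)-\E G(x,y)\|\prec_K\eps^{1/6}.
\end{equation}
By \eqref{eq:Pis} it suffices to bound $\iota_x^*G\phi'\tau_1G\iota_y$, which is Gaussian given $\phi$. By \eqref{eq:S}, the quadratic form of its first variance at a unit vector $v\in\mathfrak h$ is at most
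\[
C\eps\sum_z\|G(z,y)\|^2\|G(x,z)^*v\|^2\le C\eps\Bigl(\sum_z\|G(z,y)\|^3\Bigr)^{2/3}\|G^*\iota_xv\|_{\ell^6}^2.
\]
By \eqref{eq:a2}, $\sup_z\|G(z,y)\|\prec_K1$ and $\sum_z\|G(z,y)\|^2\prec\eps^{-1}$. So the right side is $\prec_K\eps^{1/3}$, uniformly in $v$. The other variance is treated in the same way, and both have polynomially bounded trace. Now \eqref{eq:NCK} gives \eqref{eq:conc}.

\emph{Step 3.} We follow $G_s$ from $s=0$ to $s=1$, as in the method of characteristics for random matrices \cite{vSW}. Let $Y_s=\cS[\E G_s]-\Sigma$. Gaussian integration by parts gives
\begin{equation}\label{eq:flow}
\partial_s\E G=\E[GY_sG]+Z_s,\qquad Z_s=\E\bigl[G\,\cS[G-\E G]\,G\bigr].
\end{equation}
In $Z_s(x,y)$ we may restrict the middle factor to polynomially many sites, by \eqref{eq:CT}. There its norm is $\prec_K\eps^{7/6}$, by \eqref{eq:conc}, \eqref{eq:D} and the Schur test. So \eqref{eq:a2} gives $\|Z_s(x,y)\|\prec_K\eps^{1/6}$, and hence $\|\cS[Z_s]\|\prec_K\eps^{7/6}$.

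Both $GG^*$ and $G^*G$ are at most $\im G/(\eps h)$. The Cauchy--Schwarz inequality for the completely positive map $\cS\circ\E$ therefore gives
\[
\|\cS[\E\,GY_sG]\|\le\|Y_s\|\,\frac{\|\cS[\E\im G]\|}{\eps h}\le\|Y_s\|\,\frac{C\eps+\|Y_s\|}{\eps h}.
\]
Apply $\cS$ to \eqref{eq:flow}. Gr\"onwall's lemma and \eqref{eq:init} yield $\|Y_s\|\prec_K\eps^{1+c}$ for all $s\le1$. Then \eqref{eq:flow} and \eqref{eq:a2} give $\|\partial_s\E G(x,y)\|\prec_K\eps^c$. The claim follows from \eqref{eq:init}.
\end{proof}

We now pass to the true phonon field. For Corollary~\ref{cor:pair} we allow the pair field in the measure to differ from the one in the resolvent.

\begin{prop}\label{p:comp}
Let $h'\ge0$ and fix $n$ and $x$. Then $\E_{h'}G[\phi]_n(x,0)=\cM_n(x)+O(\eps^c)$ for some $c>0$.
\end{prop}

\begin{proof}
\emph{Step 1: the coupling.} Write $\phi_z(t)=|\Lambda|^{-1/2}\sum_{p,m}\hat\phi_m(p)e^{ipz+2\pi imt/\beta}$. Let $\phi^{\rm s}$ consist of the modes with $m=0$ and $|p|\le\kappa$. There are $O(\kappa^3|\Lambda|)$ of them, and under $\Q$ they are independent of the others. Conditionally on $\phi^{\rm s}$, couple the other modes to their law under $\Q$ by Talagrand's inequality. Complete them by an independent sample $\phi_0^{\rm s}$. This gives a field $\phi_0\sim\Q$ which is \emph{independent of} $\phi^{\rm s}$. Talagrand's inequality also gives $\E\|\phi^{\rm s}\|_\Q^2\le4\Ent(\PP_{h'}|\Q)+C\kappa^3|\Lambda|$. By the chain rule for entropy and Proposition~\ref{p:ent}, $\eta=\phi-\phi_0$ satisfies $\E\|\eta\|_\Q^2\prec\eps|\Lambda|$. After a uniformly random lattice translation the joint law is translation invariant.

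Let $[\zeta]_q$ be the $L^q$ norm of the random variable $\sup_t|\zeta_z(t)|$ at one site. By Cauchy--Schwarz in $m$, any Fourier projection of $\eta$ has $[\,\cdot\,]_2\prec\eps$, and the part with $|m|>N$ has $[\,\cdot\,]_2\prec\eps N^{-1/2}$. Likewise $[\phi^{\rm s}]_2\prec\eps$.

The modes with $m\ne0$ obey a sum rule. Let $E_i$ be the eigenvalues of $H$, with Gibbs weights $\pi_i$, and let $\hat q=|\Lambda|^{-1/2}\sum_ze^{-ipz}q_z$. Since $[\hat q^*,[H,\hat q]]=\eps^2$,
\begin{equation}\label{eq:fsum}
\E_{h'}|\hat\phi_m(p)|^2=\frac{g^2}\beta\sum_{i,j}|\hat q_{ij}|^2\frac{(\pi_i-\pi_j)(E_j-E_i)}{(E_j-E_i)^2+(2\pi m/\beta)^2}\le\frac{g^2}\beta\,\frac{\eps^2}{(2\pi m/\beta)^2}\le\frac{C\eps}{m^2}.
\end{equation}

Let $\psi\in C_c^\infty(\mathbb R^3)$ be real, even and equal to $1$ on the unit ball. Define $V$ by applying the Fourier multiplier $\psi(p/\kappa)$ to $\phi^{\rm s}1(|\phi^{\rm s}|\le\eps K)$. Then $V$ is slow and independent of $\phi_0$. We decompose
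\[
\phi=\phi_0+V+\zeta,\qquad\zeta=\zeta_1+\zeta_2+\zeta_3.
\]
Here $\zeta_1=\phi^{\rm s}-V$, and $\zeta_2$ consists of the modes of $\eta$ with $|p|>\kappa$ and $|m|\le N$. The field $\zeta_1$ is the same multiplier applied to $\phi^{\rm s}1(|\phi^{\rm s}|>\eps K)$, and the kernel of the multiplier is bounded in $\ell^1$. The rest $\zeta_3$ consists of $-\phi_0^{\rm s}$, the modes of $\eta$ with $|m|>N$, and those with $|p|\le\kappa$, $0<|m|\le N$. By \eqref{eq:D} and \eqref{eq:fsum}, the first and last of these have $[\,\cdot\,]_2\le CN(\eps\kappa^3)^{1/2}$. Altogether
\begin{equation}\label{eq:zeta}
[\zeta_1]_2+[\zeta_2]_2\prec\eps,\qquad[\zeta_1]_1\prec\eps/K,\qquad[\zeta_3]_2\prec\eps N^{-1/2}.
\end{equation}

\emph{Step 2: reduction to a trace norm.} From now on $\phi_0$ and the $\zeta_j$ are multiplied by $1_B$. Put
\[
G=G[V+\phi_0],\qquad G'=G[V+\phi_0+\zeta],\qquad Z=\eps1_B1_n(G-G')1_n=\eps1_B1_nG'\zeta\tau_1G1_n.
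\]
Fix a small $\delta>0$. Proposition~\ref{p:apriori} applies conditionally on $V$. Let $\mathcal A$ be the event that its bounds hold up to a factor $\eps^{-\delta}$ at all sites of $B$. Its complement has negligible probability. For $q>0$ let
\[
\tn{X}_q^q=(\eps|B|)^{-1}\E\bigl[1_{\mathcal A}\Tr|X|^q\bigr].
\]
These quasi-norms obey H\"older's inequality. Since $\delta$ is arbitrary, we absorb powers of $\eps^{-\delta}$ in $\prec$.

The average of $\E(G-G')_n(z,z-x)$ over $z\in B$ is at most $\tn Z_1$ plus a negligible error. By \eqref{eq:CT} the cutoff $1_B$ changes this average by $O(\eps^3)$. In view of translation invariance and Proposition~\ref{p:law}, applied conditionally on $V$, it suffices to show that $\tn Z_1\prec K^{-1/6}$.

Let $d(X)=\tn{\min(|X|,1)}_1$. Since $\|Z\|\le2/h$, we have $\tn Z_1\le Cd(Z)$. Also $d(X)\le\tn X_q^q$ for $q\le1$. Finally $d$ is subadditive. This is Rotfel'd's inequality \cite{Rot}, which states that $X\mapsto\Tr u(|X|)$ is subadditive for concave increasing $u$ with $u(0)=0$. So we may split $Z$ and estimate each part in its own quasi-norm.

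\emph{Step 3: the estimates.} For any $X$ we have $\|\zeta_jX\|_2^2\le\sum_{z\in B}\sup_t|\zeta_{j,z}(t)|^2\|\iota_z^*X\|_2^2$. Combine this with $G'=G-G'\zeta\tau_1G$, $\|\eps G'\|\le1/h$, \eqref{eq:zeta} and Proposition~\ref{p:apriori}. We get
\begin{gather*}
\tn{\eps1_BG'}_2\prec1,\qquad\tn{\eps1_BG'A^{1/2}1_{\le2N}}_2\prec(\eps N)^{1/2},\\
\tn{\zeta_3G}_2+\tn{(\zeta_1+\zeta_2)1_{>N}G1_n}_2\prec N^{-1/2}.
\end{gather*}
So $Z=Z_1+Z_2+Z_3$, where $\tn{Z_3}_1\prec N^{-1/2}$ and $Z_j=\eps1_B1_nG'\zeta_j\tau_11_{\le N}G1_n$ for $j=1,2$. The fields $\zeta_1$ and $\zeta_2$ change the frequency index by at most $N$. Hence
\[
Z_j=\bigl(\eps1_B1_nG'A^{1/2}1_{\le2N}\bigr)\,Y_j\,\bigl(A^{1/2}G1_n\bigr),\qquad Y_j=1_{\le2N}A^{-1/2}\zeta_j\tau_1A^{-1/2}1_{\le N},
\]
and $\|A^{1/2}G\|\prec\eps^{-1/2}$ on $\mathcal A$.

By the first bound in \eqref{eq:A}, $\|Y_1\|_1\le CN\lge\sum_z|\zeta_{1,z}|$. So $\tn{Y_1}_1\prec N/K$, and
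\[
\tn{Z_1}_{2/3}\prec N^{3/2}/K=K^{-1/4}.
\]
For $Y_2$ we use the last bound in \eqref{eq:A}. It gives
\[
\|Y_2\|_2^2\le CK^2N\sum_{p,m}|\hat\zeta_{2,m}(p)|^2\int\frac{\ud k}{f(\xi(k))f(\xi(k+p))}.
\]
The total mass of $\E|\hat\zeta_2|^2$ is $\prec\eps^2|B|$. By translation invariance, the cutoff $1_B$ convolves this measure with a Fej\'er kernel. So only a fraction $O(\eps^5)$ of the mass lies in $|p|\le\kappa/2$, where we bound the integral by $C/\eps$. On the rest \eqref{eq:two} bounds the integral by $O_\prec(\eps^{-1}K^{-4})$. Thus $\tn{Y_2}_2^2\prec NK^{-2}$ and $\tn{Z_2}_1\prec N/K=K^{-1/2}$. Adding the three parts gives $d(Z)\prec K^{-1/6}$.
\end{proof}

Proposition~\ref{p:comp} with $h'=h$ and \eqref{eq:FK} give the estimate of Theorem~\ref{thm:main} for any solution of \eqref{eq:E}. Two solutions thus give measures $e^{i\theta_n}\ud\nu$ with the same Fourier coefficients, so they coincide. This concludes the proof of Theorem~\ref{thm:main}.

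\begin{proof}[Proof of Corollary~\ref{cor:pair}]
All claims but the last follow from Theorem~\ref{thm:main} and Proposition~\ref{p:eli}. Since $\cD_\phi$ anticommutes with $\sigma_3$, formula \eqref{eq:FK} gives, for $0<h'<h$,
\[
\frac{F_n(h')}{h'}=\frac\eps2\,\E_{h'}\Tr\bigl[(\cD_\phi^2+\eps^2h'^2)^{-1}\bigr]_n(0,0)\ge\frac1{2h}\,\E_{h'}\im\Tr G[\phi]_n(0,0).
\]
Let $h'\downarrow0$ at fixed $L$. Then $\PP_{h'}\to\PP_0$ in total variation. By Proposition~\ref{p:comp} with $h'=0$, the lower limit of $\partial_hF_n|_{h=0}$ is at least $\pi h^{-1}\int\sin\theta_n^0\ud\nu$. As $h>0$ is arbitrary, it is infinite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Let $T_*$ be the claimed expression for $T_c$ without the $o(1)$. We consider a nonzero solution in two cases: either $h=0$, or $0<h\le\lambda^4$ and $T\le T_*$. In both $T\le1$. All errors below are uniform as $g\to0$. Put $\ell(\omega)=(1+\omega^2)^{-1}$, $\ell_n=\ell(\omega_n)$, $\bar\nu=\nu/N_0$, and
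\[
\Delta=\sup_{n,k}\Delta_n(k),\qquad I=\pi T\sum_m\ell_m\int\frac{\Delta_m}{\sqrt{\omega_m^2+\Delta_m^2}}\ud\bar\nu.
\]
The function $e(\omega,\omega')=\frac12\ell(\omega-\omega')+\frac12\ell(\omega+\omega')-\ell(\omega)\ell(\omega')$ is smooth and vanishes on both axes. It satisfies $\pi T\sum_m|e(\omega_n,\omega_m)/\omega_m|\le C\min(1,|\omega_n|)$. Moreover $\lambda_{n-m}=g^2\ell+g^4\Pi\ell^2+O(g^6\ell)$, with $\ell$ evaluated at $\omega_n-\omega_m$. Since $\Delta_n=\omega_nb_n/a_n$, formula \eqref{eq:ab} gives
\begin{equation}\label{eq:rough}
\Delta_n(k)=h+\lambda\ell_nI+O(\lambda\Delta).
\end{equation}
So $\Delta$ is comparable to $h+\lambda I$, and
\[
c\Delta\log\frac1{T+\Delta}\le I\le C\Delta\Bigl(1+\log_+\frac1{T+\Delta}\Bigr).
\]
It follows in both cases that $e^{-C/\lambda}\le T+\Delta\le2\lambda^3$.

Now let $0<\omega_n\le\lambda$. We have $\lambda^-_{nm}\le Cg^2\omega_n$ and $\pi T\sum_{m\ge0}(1-\cos\theta_m)\le C\Delta$. With $\sum_m\lambda^-_{nm}=\sum_{|j|\le n}\lambda_j$ this gives $a_n/\omega_n=1+\lambda+O(\lambda^2)$. In the $g^4$ term of $b_n$ we may replace $\ell^2$ by $\ell_m$ and, by \eqref{eq:rough}, $\sin\theta_m$ by its average over $S$. This gives
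\[
b_n(k)=h+\lambda I\Bigl(1+g^2\int\Pi(k-k')\ud\bar\nu(k')\Bigr)+O(\lambda^2\Delta).
\]
Define $\bar\Delta=(h+\lambda I(1+g^2\bar\Pi))/(1+\lambda)$. For $|\omega_n|\le\lambda$ we then have $\Delta_n=\bar\Delta(1+O(\lambda))$ and $\int\Delta_n\ud\bar\nu=\bar\Delta(1+O(\lambda^2))$. For all $n$, \eqref{eq:rough} gives $\Delta_n\ge\bar\Delta(\ell_n+O(\lambda))$, with equality if $h=0$.

We insert this in $I/\bar\Delta$. Replacing $\Delta_m$ by $\bar\Delta$ under the square root costs $o(1)$. In the numerator, the frequencies below $\lambda$ give an error $O(\lambda^2)\cdot C/\lambda$ and the others an error $O(\lambda|\log\lambda|)$. So
\[
\frac1\lambda+1-\frac{\bar\Pi}{N_0}+o(1)\ge\frac I{\bar\Delta}\ge\pi T\sum_m\frac{\ell_m^2}{\sqrt{\omega_m^2+\bar\Delta^2}}+o(1),
\]
with equalities if $h=0$. As $T+\bar\Delta\to0$, the last sum equals $\log\frac{2e^\gamma}{\pi T}-\frac12-\mathcal F(\bar\Delta/T)+o(1)$. Hence
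\begin{equation}\label{eq:BCS}
\mathcal F(\bar\Delta/T)\ge\log(T_*/T)+o(1),\qquad\text{with equality if }h=0.
\end{equation}
The function $\mathcal F$ increases from $0$ to $\infty$. So the equality shows that $T_c\le(1+o(1))T_*$. If $T\le(1-\delta)T_*$ and $g$ is small, the inequality bounds $\bar\Delta$ from below uniformly as $h\downarrow0$, and $T$ is superconducting. Thus $T_c/T_*\to1$. At $T=tT_c$ the equality in \eqref{eq:BCS} then gives $\Delta_n/T_c\to\Xi(t)$ for the solution $\theta^0$, for each $n$ and uniformly on $S$.

Finally, the upper left entry of $\mathcal G_n(0)$ is $\int(E+i\eps\omega_n)^{-1}\ud\varrho(E)$. By Theorem~\ref{thm:main} and the above, the Stieltjes transform of the rescaled density of states converges at the points $z=(2j+1)\pi ti$, $j\ge0$, to
\[
\frac{\mathcal P(0)}{N_0}+\frac{\pi z}{\sqrt{\Xi(t)^2-z^2}}.
\]
Herglotz functions bounded at one point form a normal family. They are determined by their values at these points, since the points violate the Blaschke condition. So the convergence is locally uniform in the upper half-plane, and the measures converge vaguely. The limiting measure has density $|E|(E^2-\Xi(t)^2)^{-1/2}$ on $|E|>\Xi(t)$.
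\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{And} Anderson, P.W.: Theory of dirty superconductors. J. Phys. Chem. Solids \textbf{11}, 26 (1959)
\bibitem{BCS} Bardeen, J., Cooper, L.N., Schrieffer, J.R.: Theory of superconductivity. Phys. Rev. \textbf{108}, 1175 (1957)
\bibitem{BDH} Black, A., Drogin, R., Hern\'andez, F.: Self-consistent equations and quantum diffusion for the Anderson model. arXiv:2506.06468
\bibitem{BSS} Blankenbecler, R., Scalapino, D.J., Sugar, R.L.: Monte Carlo calculations of coupled boson-fermion systems. I. Phys. Rev. D \textbf{24}, 2278 (1981)
\bibitem{DP} Duffield, N.G., Pul\'e, J.V.: A new method for the thermodynamics of the BCS model. Commun. Math. Phys. \textbf{118}, 475 (1988)
\bibitem{Eli} Eliashberg, G.M.: Interactions between electrons and lattice vibrations in a superconductor. Sov. Phys. JETP \textbf{11}, 696 (1960)
\bibitem{ES} Erd\H os, L., Salmhofer, M.: Decay of the Fourier transform of surfaces with vanishing curvature. Math. Z. \textbf{257}, 261 (2007)
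\bibitem{Est} Esterlis, I., et al.: Breakdown of the Migdal--Eliashberg theory: a determinant quantum Monte Carlo study. Phys. Rev. B \textbf{97}, 140501 (2018)
\bibitem{FMRT} Feldman, J., Magnen, J., Rivasseau, V., Trubowitz, E.: An intrinsic $1/N$ expansion for many-fermion systems. Europhys. Lett. \textbf{24}, 437 (1993)
\bibitem{FT} Feldman, J., Trubowitz, E.: The flow of an electron-phonon system to the superconducting state. Helv. Phys. Acta \textbf{64}, 213 (1991)
\bibitem{FU} Feyel, D., \"Ust\"unel, A.S.: Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space. Probab. Theory Relat. Fields \textbf{128}, 347 (2004)
\bibitem{FLLS} Frank, R.L., Lewin, M., Lieb, E.H., Seiringer, R.: A positive density analogue of the Lieb--Thirring inequality. Duke Math. J. \textbf{162}, 435 (2013)
\bibitem{Haag} Haag, R.: The mathematical structure of the Bardeen--Cooper--Schrieffer model. Nuovo Cimento \textbf{25}, 287 (1962)
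\bibitem{HP} Hainzl, C., Panza, R.: A simple derivation of the zero-temperature BCS functional from the reduced BCS Hamiltonian. arXiv:2609.04060
\bibitem{HS1} Hainzl, C., Seiringer, R.: Critical temperature and energy gap for the BCS equation. Phys. Rev. B \textbf{77}, 184517 (2008)
\bibitem{HS2} Hainzl, C., Seiringer, R.: The BCS critical temperature for potentials with negative scattering length. Lett. Math. Phys. \textbf{84}, 99 (2008)
\bibitem{vH} van Handel, R.: Structured random matrices. In: Convexity and Concentration, IMA Vol. Math. Appl. 161. Springer (2017)
\bibitem{HL} Henheik, J., Lauritsen, A.B.: Universal behavior of the BCS energy gap. arXiv:2312.11310
\bibitem{Hol} Holstein, T.: Studies of polaron motion. Part I. Ann. Phys. \textbf{8}, 325 (1959)
\bibitem{KAY} Kiessling, M.K.-H., Altshuler, B.L., Yuzbashyan, E.A.: Bounds on $T_c$ in the Eliashberg theory of superconductivity. III: Einstein phonons. arXiv:2409.02121
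\bibitem{Lau} Lauritsen, A.B.: The BCS energy gap at low density. arXiv:2009.03701
\bibitem{Mar} Marsiglio, F.: Eliashberg theory in the weak coupling limit. arXiv:1807.04907
\bibitem{Mig} Migdal, A.B.: Interaction between electrons and lattice vibrations in a normal metal. Sov. Phys. JETP \textbf{7}, 996 (1958)
\bibitem{Pis} Pisier, G.: Probabilistic methods in the geometry of Banach spaces. In: Probability and Analysis, Lecture Notes in Math. 1206. Springer (1986)
\bibitem{PEAC} Prokof'ev, N., Esterlis, I., Abanov, A., Chubukov, A.: Limits of validity for Migdal--Eliashberg theory: role of polarons/bi-polarons. arXiv:2604.14293
\bibitem{Rens} Rens, D.: Hidden convexity of the Eliashberg condensation energy: existence, uniqueness and continuity of the superconducting state. arXiv:2611.21773
\bibitem{Rot} Rotfel'd, S.Yu.: Remarks on the singular numbers of a sum of completely continuous operators. Funct. Anal. Appl. \textbf{1}, 252 (1967)
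\bibitem{Rum} Rumin, M.: Balanced distribution-energy inequalities and related entropy bounds. Duke Math. J. \textbf{160}, 567 (2011)
\bibitem{vSW} von Soosten, P., Warzel, S.: Random characteristics for Wigner matrices. Electron. Commun. Probab. \textbf{24} (2019)
\bibitem{Tal} Talagrand, M.: Transportation cost for Gaussian and other product measures. Geom. Funct. Anal. \textbf{6}, 587 (1996)
\bibitem{YA1} Yuzbashyan, E.A., Altshuler, B.L.: Migdal--Eliashberg theory as a classical spin chain. Phys. Rev. B \textbf{106}, 014512 (2022)
\bibitem{YA2} Yuzbashyan, E.A., Altshuler, B.L.: Breakdown of the Migdal--Eliashberg theory and a theory of lattice-fermionic superfluidity. Phys. Rev. B \textbf{106}, 054518 (2022)
\end{thebibliography}
\end{document}
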